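\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Zam}{Remark}[section]
\newtheorem{Hyp}{Conjecture}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{A Bourgain--Kontorovich theorem for Korobov's optimal coefficients in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zaremba's conjecture says that for each $N$ some planar lattice rule with $N$ nodes has index $\gg N$. In dimension $d$ the expected order is $N/(\log N)^{d-2}$, while the classical bound is $N/(\log N)^{d-1}$. We prove that the expected order is attained for almost all $N$, for every $d\ge3$. On the Korobov class of smoothness $\alpha$ the same rules have error $O(N^{-\alpha}(\log N)^{\alpha(d-2)+1})$, which improves Bakhvalov's estimate by the factor $(\log N)^{\alpha-1}$.

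Bibliography: 20 titles.
\end{abstract}

\section{Introduction}
For $x\in\Z^d$ put $\overline x=\prod_i\max(1,|x_i|)$. For $a\in\Z^d$ let $\Lambda(a,N)$ be the lattice of solutions of $a\cdot x\equiv0\pmod N$, and let
$$
\rho(a,N)=\min_{x\in\Lambda(a,N)\setminus0}\overline x,\qquad
P_\alpha(a,N)=\sum_{x\in\Lambda(a,N)\setminus0}\overline x^{\,-\alpha}\quad(\alpha>1).
$$
The first quantity is the Zaremba index. The second is the largest error of Korobov's formula $N^{-1}\sum_{k\le N}f(ka/N)$ \cite{Kor} on periodic functions with $|\hat f(x)|\le\overline x^{\,-\alpha}$.

For $a=(1,b)$ the ratio $N/\rho$ is comparable to the largest partial quotient of $b/N$. In dimension $d$ a random $\Lambda(a,N)$ has about $(\log N)^{d-1}/M$ vectors with $\overline x\le N/M$, and there are about $N^{d-1}$ lattices. The Poisson heuristic therefore predicts that the best $M$ has order $(\log N)^{d-2}$.

\begin{Hyp}[for $d=2$, Zaremba's conjecture \cite{Z72}]\label{conj}
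For every $N\ge2$ there is $a\in\Z^d$ with $\rho(a,N)\gg_d N/(\log N)^{d-2}$.
\end{Hyp}

For $d=2$, Bourgain and Kontorovich \cite{BK} proved this for almost all $N$. Frolenkov and Kan \cite{FK} obtained a positive proportion by elementary means, and Kan \cite{Kan} further reduced the bound on the partial quotients. The recent preprints of Shkredov \cite{Shk} and Zhang \cite{Zh} treat all $N$. For $d\ge3$ one has the following classical result.

\begin{Th}[Bakhvalov \cite{Bakh}, Zaremba \cite{Z74}]\label{old}
For every $N\ge2$ there is $a$ with $\rho(a,N)\gg N/(\log N)^{d-1}$. For prime $N$ there is $a$ with $P_\alpha(a,N)\ll N^{-\alpha}(\log N)^{\alpha(d-1)}$.
\end{Th}

\begin{Zam}
See \cite{Byk,Ill} for later work on these rules. We know of no published result that lowers either power of the logarithm when $d\ge3$. In the related problem for real vectors, Badziahin \cite{Bad} and Fregoli and Kleinbock \cite{FrK} replaced one logarithm by an iterated logarithm.
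\end{Zam}

Our main result is Conjecture \ref{conj} for almost all moduli.

\begin{Th}\label{main}
Let $d\ge3$ and $\alpha>1$. For all but $O(Q(\log Q)^{-1/3})$ integers $N\le Q$ there is $a\in\Z^d$, with all coordinates prime to $N$, such that
\begin{equation}\label{goal}
\rho(a,N)\gg\frac{N}{(\log N)^{d-2}},\qquad
P_\alpha(a,N)\ll\frac{(\log N)^{\alpha(d-2)+1}}{N^\alpha}.
\end{equation}
The implied constants depend only on $d$ and $\alpha$.
\end{Th}

\begin{Zam}
Averaging over $N$ is essential to the proof. We do not obtain Conjecture \ref{conj} for every $N$.
\end{Zam}

Write a lattice as $h\Z^d$, where $h$ has rows $v_1,\dots,v_d$. The conditions to be imposed are indexed by the points of a simplex. They fall into $d$ groups, and the $j$-th group hardly depends on $v_j$. For $d=2$ this is the bilinear structure used in \cite{BK}. For $d\ge3$ we must count simplices in a hypergraph whose density is a negative power of $N$.

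The required counting lemma is proved in \S\ref{count}. It uses majorants as in \cite{GT,CFZ}, but needs no linear forms hypothesis. The weights are introduced in \S\ref{model} and studied on spaces of affine lattices in \S\S\ref{affine}--\ref{cut}. There we use the ideas of anisotropic norms \cite{GL}, of the Peres--Schlag method \cite{PS}, and of averaging over directions as in \cite{PP}. In \S\ref{vertex} each group of conditions is shown to be quasirandom. The determinant is treated in \S\ref{determinant}, and the proof is completed in \S\ref{final}.

\section{Notation}
The letters $C,c$ denote positive constants depending on $d$ and $\alpha$, which may change from line to line. The same holds for the constants in $\ll$ and $O$. We choose a large integer $\ell$ in \S\ref{affine}, and then, in \S\ref{vertex} and in this order, $K$ large, $\theta$ small, $A$ large and $\varepsilon$ small. Exponents do not depend on $\theta,A,\varepsilon$ unless this is displayed. Finally $Q$ is large, and
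$$L=\log Q,\qquad M=L^{d-2}/\varepsilon .$$
We write $e(x)=e^{2\pi ix}$. A system of $n$ integer rows is \emph{primitive} if it maps $\Z^d$ onto $\Z^n$.

\section{A counting lemma}\label{count}
Let $v_1,\dots,v_n$ be independent given a random variable $g$. Every function may depend on $g$. A function on $e\subset\{1,\dots,n\}$ is a function of $(v_i)_{i\in e}$. A \emph{cut function} on $e$ is a product $\prod_{i\in e}a_i$, where $|a_i|\le1$ and $a_i$ is a function on $e\setminus\{i\}$. A \emph{mixture of weight $T$} is $T$ times an average of cut functions. Put $\|f\|_\square=\sup|\E f\psi|$, the supremum being over cut functions.

A \emph{$\gamma$-tower} is a family $F_T\ge0$, $T\ge2$, such that
\begin{equation}\label{tower}
F_T\le T'^{\gamma}F_{T'}\ \ (T\le T'),\qquad \|F_T-1\|_\square\le1/T,\qquad F_T=1\ \text{for large }T.
\end{equation}

\begin{Le}\label{counting}
Let $\mathcal E$ be a family of subsets of $\{1,\dots,n\}$, none containing another. There are $\gamma_0,c>0$ depending only on $n$ with the following property. If each $|f_e|$ is at most the term $F_2$ of a $\gamma_0$-tower on $e$, then
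$$\Bigl|\E\prod_{e\in\mathcal E}f_e\Bigr|\ll_n\min_e\|f_e\|_\square^c .$$
\end{Le}
\begin{proof}
Write $\gamma=\gamma_0$. If $|f|\le F_2$ and $\psi$ is a mixture of weight $T'$, then $|\psi|^2$ has weight $T'^2$. The Cauchy--Schwarz inequality with respect to $F_T$ gives
\begin{equation}\label{weak}
|\E f\psi|\le2T^\gamma\bigl(\|\psi\|_2+T^{-1/2}T'\bigr).
\end{equation}
Call $e$ sparse unless $|f_e|\le1$. For $e_0\in\mathcal E$ put $D=\E[\prod_{e\ne e_0}f_e\mid e_0]$. We prove by induction on $k$:

\smallskip
$(A_k)$ \emph{If at most $k$ edges other than $e_0$ are sparse, then $\|D\|_4\ll1$, and for each $T\ge2$ there is a mixture $\psi_T$ of weight $T^C$ with $\|D-\psi_T\|_2\le1/T$.}
\smallskip

Given $(A_k)$, apply \eqref{weak} to $\psi_{T^2}-\psi_T$, $\psi_{T^4}-\psi_{T^2},\dots$. This gives $|\E f_{e_0}(D-\psi_T)|\ll T^{-1/2}$. So $(A_k)$ implies the bound $|\E\prod f_e|\ll\|f_{e_0}\|_\square^c$ under the same hypothesis. We call this bound $(B_k)$.

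For $k=0$, $D$ is itself a mixture. Assume $(A_k)$, and let $k+1$ edges other than $e_0$ be sparse. Replace each sparse $f_e$ by its $F_T$ and the others by $1$, and call the resulting conditional expectation $D_T$. Test $D_T$ against a bounded function on $e_0$, and replace the factors $F_T$ by $1$ one at a time. By $(B_k)$, $\|D_T-1\|_1\ll T^{-c}$. Since $|D|\le T^{C\gamma}D_T$ for all $T$, we get $\|D\|_4\ll1$.

Fix a sparse edge $e\ne e_0$. By \eqref{weak} and the minimax theorem there is $W$ on $e$ with $\|W\|_2\ll T^{4\gamma}$ and $\|f_e-W\|_\square\ll1/T$. Let $D_W$ be $D$ with $W$ in place of $f_e$. For $|a|\le1$ on $e_0$ we have $\E a(D-D_W)=\E(f_e-W)D'$, where $(A_k)$ applies to the function $D'$ on $e$. Approximating $D'$ by a mixture gives
$$\|D-D_W\|_1\ll T^{-c_1},$$
with $c_1$ independent of $\gamma$. This remains true if $W$ is truncated at height $T$, since that changes $W$ by $O(T^{-1/4})$ in $L^{4/3}$ and $\|D'\|_4\ll1$.

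Let $\mathcal G$ be the set where $\E[|W|\mid e\cap e_0]\le T^{c_1/10}$. Its complement has measure $\ll T^{-c_1/20}$. Put $W'=W\1_{\mathcal G}$, so that $D_{W'}=D_W\1_{\mathcal G}$. Majorize the other $k$ sparse functions by their $F_{T'}$, for any $T'\ge T^C$, and use $(B_k)$. Then $|D_{W'}|$ is at most $T'^{C\gamma}$ times a function within $O(TT'^{-c})$ in $L^1$ of $\E[|W'|\mid e_0]\le T^{c_1/10}$. Hence $\|D_{W'}\|_4\ll T^{c_1/5}$.

Interpolating between $L^1$ and $L^4$ on $\mathcal G$, and using $\|D\|_4\ll1$ off $\mathcal G$, we get $\|D-D_{W'}\|_2\ll T^{-c}$. Now $(A_k)$ applies to $D_{W'}/T$. This proves $(A_{k+1})$.
\end{proof}

We fix $\gamma_0$ for $n=2d$, decreasing it when needed.

\section{Random lattices and their weights}\label{model}
Let $o=(L/d,\dots,L/d)$ and $a_t=\mathrm{diag}(e^{t_i})$. Consider the net
$$\cN=\Bigl\{t\in o+\ell\Z^d:\ \sum t_i=L,\ t_i\ge0\Bigr\}.$$
A \emph{base} is a point $b$ with $\sum b_i=L$ and $r=r(b)=\min b_i\ge L^{1/5}$. Given $b$ and $j$, put
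$$k_l(t)=(t_j-b_j)-(t_l-b_l),\qquad \cK_j(b)=\{t:\ k_l(t)\ge0\text{ for all }l\}.$$
To \emph{advance the face $l$ by $s$} is to change $b$ so that $k_l$ decreases by $s$ and the other $k$'s are unchanged. A \emph{move of size $\tau$ at $t$} is a row operation $v_i\mapsto v_i+\tau e^{t_i-t_l}v_l$.

Let $\varpi$ be the probability density on $\R^d$ proportional to $(1-|10du|^2)_+^{C}$, with $C$ large. Choose a set $J$ of \emph{real} rows. The random matrix $h$ at the base $b$ has rows
$$v_i=e^{b_i}(\mathbf e_i+u_i)g .$$
Here $g$ is a reduced representative of a Haar random point of $\SL_d(\R)/\SL_d(\Z)$, and the rows are independent given $g$. For $i\in J$ the vector $u_i$ has density $\varpi$. For $i\notin J$ the row $v_i\in\Z^d$ has mass $e^{-db_i}\varpi(u_i)$.

Unfolding the integral over $g$ shows that the law of $\Lambda=h\Z^d$ does not depend on $b$. It is $Q^{-d}\omega(\det\Lambda/Q)$ times the product of Lebesgue and counting measures on the rows, modulo $\SL_d(\Z)$. The function $\omega$ is bounded, supported in $[1/2,2]$ and $\gg1$ near $1$. When $J\ne\emptyset$ we \emph{normalize} $\Lambda$ by multiplying a specified real row by $Q/\det h$, and functions are evaluated on the normalized lattice. Its law $m_J$ is invariant under moves of the real rows that preserve the determinant.

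For $|J|\ge2$ let $Y_J$ be the set where the rows outside $J$ are primitive. It has $m_J$-measure $\gg1$. With its Haar measure it is the quotient of $\SL_{|J|}(\R)\ltimes\R^{|J|(d-|J|)}$ by the integer points.

Let $\lambda_1$ be the first minimum for the maximum norm, and put
$$H_t(\Lambda)=\min\bigl(\lambda_1(a_t^{-1}\Lambda)^{-1},\,e^{\min t_i}\bigr)^d .$$

\begin{Le}\label{first}
For every $J$ the set $\{H_t>H\}$ has measure $\ll1/H$.
\end{Le}
\begin{proof}
Let $J=\emptyset$. A vector $x\ne0$ whose coordinates have greatest common divisor $n$ is a primitive vector of $\ll n^{d-1}(Q/n)^{d-1}$ integer lattices of determinant at most $2Q$, by the Hermite normal form. This has measure $\ll1/Q$. If $H_t>H$, there is such an $x$ in a box of volume $\ll Q/H$ with all sides $\ge1$. Real rows are obtained by replacing $\Z$ by $q^{-1}\Z$ and letting $q\to\infty$.
\end{proof}

Errors $O(e^{-cr})$ are called \emph{negligible}. They will only multiply functions bounded by $e^{\delta r}$, where $\delta\to0$ with $\varepsilon$. By Lemma \ref{first} we may discard the $g$ with $\|g\|>e^{cr}$. The mass of each integer row is then $1$ up to a negligible error, and we are in the setting of \S\ref{count}. If a function is $e^{cr}$-Lipschitz in $u_i$, then rounding $v_i$ lets us pass between real and integer $v_i$ with negligible error.

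Let $\beta_t(\Lambda)$ be the average of $\min(1,(H_t/M)^\alpha)$ over the lattices $a_tpa_t^{-1}\Lambda$, where $p$ has a smooth density near the identity matrix. Put
$$\varphi_t=\exp\Bigl(-\frac{\beta_t}{1-\beta_t+L^{-2}}\Bigr),\qquad \Phi_R=\prod_{t\in R}\varphi_t\quad(R\subset\cN).$$
Then $1-\varphi_t\asymp\beta_t$ and $\E\beta_t\ll1/M$. Along moves at $t$, derivatives of $\varphi_t$ of any fixed order are $\ll1-\varphi_t$, and the first derivatives of $\log\varphi_t$ are $\ll L^4$. We use two consequences.
\begin{itemize}
\item[(a)] If $R\subset\cK_i(b)$, then $\log\Phi_R$ is $L^C$-Lipschitz in $u_i$. If $R$ is within distance $k$ of $\cK_i(b)$, the constant is $L^Ce^{Ck}$.
\item[(b)] If $t_i-t_l$ is constant on $R$, then the derivatives of $\Phi_R$ along the group $\SL_2(\R)$ acting on the rows $i,l$, with moves measured at $t\in R$, are $\ll1-\Phi_R$.
\end{itemize}

A \emph{test at $(b,j)$} is a product $\prod_{i\ne j}a_i$, where $|a_i|\le1$ and $a_i$ does not depend on $v_i$. It may depend on $g$ and $v_j$. Let $\|f\|_{b,j}$ be the supremum of $|\E f\prod a_i|$. A \emph{$\gamma$-tower at $(b,j)$} is a family satisfying \eqref{tower} in this norm, with $\log F_T$ being $L^C$-Lipschitz in $u_j$. We call $f$ \emph{tame} at $(b,j)$ if $|f|+|\nabla_{u_j}f|\le L^CF_2$ for a $\gamma_0$-tower. We call it \emph{$\gamma$-tame} if, moreover, the tower is a $\gamma$-tower and $|f|\le L^\gamma F_2$. A sum of $L^C$ tame functions is tame, since towers can be averaged.

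\begin{Le}\label{tame}
Let $f_i$ be tame at $(b,i)$ for $1\le i\le d$. Then $|\E\prod f_i|\ll L^C\|f_j\|_{b,j}^c$. If the $f_i$ with $i\ne j$ are $\gamma$-tame, then
$\E\prod|f_i|\ll L^{C\gamma}\,\E|f_j|+L^{-10}$.
\end{Le}
\begin{proof}
The averages $\bar F_T$ of the $i$-th tower over $v_i$ form a tower in the sense of \S\ref{count}, and $F_T\le L^C\bar F_T$. Partition the range of each $u_i$ into cells of diameter $\delta$ and measure $\ge\delta^C$, and replace $f_i$ by its average over the cell containing $u_i$. By Lemma \ref{counting} the error is $\ll\delta L^C$ and the main term is $\ll(L/\delta)^C\|f_j\|^c_{b,j}$. Optimizing $\delta$ gives the first claim. For the second, majorize $f_i$, $i\ne j$, by $(LT)^\gamma F_T$ with $T=L^{C}$. Then use the first claim to replace each $F_T$ by $1$.
\end{proof}

\begin{Le}\label{change}
Let $J\ne\emptyset$, and let $\psi$ be the conditional expectation of a test at $(b,j)$ given the normalized lattice.

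\textup{(i)} If $b'$ is obtained by advancing all faces by the same $s\ge0$, then $\psi$ is $O(1)$ times an average of tests at $(b',j)$.

\textup{(ii)} Let the face $y$ be advanced by $s\ge0$ and all the others by $s'\ge s$. After the row $y$ is made real, the same holds up to a negligible error, except that $a_y$ is only invariant under $v_y\mapsto v_y+\delta v_j$.
\end{Le}
\begin{proof}
Let $D_\lambda$ multiply the normalizing row by $\lambda$. Unfolding gives
\begin{equation}\label{unfold}
\psi(h)=\int_0^\infty\!\!\int_{\SL_d(\R)}W(a_b^{-1}D_\lambda hg^{-1})\prod_{i\ne j}a_i(g,D_\lambda h)\,dg\,\frac{d\lambda}\lambda ,
\end{equation}
where $W$ is a fixed compactly supported function with many derivatives. Fix $v_j$, and in case (ii) also the line $v_y+\R v_j$. The remaining variables of the random matrix at $b'$ vary by moves of bounded size at $b$. So the pairs $(g,\lambda)$ that contribute form a set of bounded measure, and $W$ has a Fourier series in these variables with coefficients of sum $O(1)$. In case (ii), the factor depending on the position on the line is put into some $a_l$ with $l\ne y$. If $v_y$ was an integer row, we keep its rounded value in the $a_l$ and use the real value in $W$.
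\end{proof}

\section{Estimates on spaces of affine lattices}\label{affine}
Let $j,y\in J$ and $Y=Y_J$. Let $X_s(\delta)$ and $U_s(\tau)$ be the operators on $L^2(Y)$ induced by
$$v_y\mapsto v_y+\delta e^{-s}v_j,\qquad v_j\mapsto v_j+\tau e^{s}v_y .$$
The resulting representation of $\SL_2(\R)$ has a spectral gap: for $f,f'$ of mean zero,
\begin{equation}\label{gap}
|\langle pf,f'\rangle|\ll\|p\|^{-c}\mathcal S(f)\mathcal S(f'),
\end{equation}
where $\mathcal S$ is a Sobolev norm of fixed order along $\SL_2(\R)$; see \cite{Rat,Kl}. (The nonzero frequencies on the torus fibres give a tempered representation. On the base one uses the gap for $\SL_{|J|}(\Z)$.)

Let $\chi$ range over functions supported in $[-1,1]$ with $\|\chi\|_{C^1}\le1$. Define
$$|f|_s=\sup_{\chi,\,|\tau|\le1}\Bigl\|\int\chi(\delta)X_s(\delta)U_s(\tau)f\,d\delta\Bigr\|_2,\qquad
\|f\|_{(s)}=|f|_s+|U_s'(0)f|_s .$$

\begin{Le}\label{contract}
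If $\E f=0$ and $k\ge0$, then $\|f\|_{(s-k)}\ll e^{-ck}\|f\|_{(s)}$.
\end{Le}
\begin{proof}
Take $s=0$, $\|f\|_{(0)}=1$ and $B=e^k$. The derivative term gains the factor $1/B$ by scaling. It remains to bound $PU(\tau_0)f$, where $|\tau_0|\le1/B$ and $P=B^{-1}\int\chi(\delta/B)X(\delta)\,d\delta$.

Let $\rho$ be a small power of $1/B$. With error $O(\rho)$ we may assume that $\chi$ is smooth at scale $\rho$, and replace $U(\tau_0)f$ by a smooth average $f_1$ of $U(\tau)f$ over $|\tau|\le\rho$. Then
$$\|Pf_1\|_2^2=\int p(n)\langle X(n)f_1,f_1\rangle\,dn,$$
where $p\ll1/B$ is smooth at scale $\rho B$.

Let $D(\sigma)=\mathrm{diag}(e^\sigma,e^{-\sigma})$. A $C^4$ function on a unit interval is a bounded superposition of convolutions of two admissible $\chi$'s: divide it by $\chi*\chi$ and expand in a Fourier series. So the integral of $\langle D(\sigma)X(n)U(\tau)f,U(\tau')f\rangle$ against a weight in $n$ is bounded by the sum of the $C^4$ norms of the weight on unit intervals. This justifies the following changes of weights.

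First remove the range $|n|\le\rho B$ smoothly. For the other $n$ use the identity
$$U\Bigl(\frac{e^\sigma-1}n\Bigr)X(n)\,U\Bigl(\frac{e^{-\sigma}-1}n\Bigr)=D(\sigma)X(ne^\sigma),\qquad|\sigma|\le\rho^C .$$
The two factors $U$ change the weights defining $f_1$ by $O(\rho^{-C}/B)$, and replacing $ne^\sigma$ by $n$ costs $O(\rho)$. Averaging over $\sigma$ gives $\|Pf_1\|_2^2=\langle Pf_1,Pf_2\rangle+O(\rho)$, where $f_2$ is a smooth average of $D(\sigma)f_1$.

Finally $Pf_2=Pf_3+O(\rho)$, where $f_3$ is a smooth average of $X(\delta)f_2$ over $|\delta|\le1$. The vector $f_3$ has been smoothed in all three directions, so $\mathcal S(f_3)\ll\rho^{-C}$. By \eqref{gap}, $\|Pf_3\|_2\ll\rho^{-C}B^{-c}$.
\end{proof}

\begin{Le}\label{ratio}
Let $\ell$ be large and $\eta$ small. Let $0\le\phi_s\le1$, $s\in\ell\Z$, be functions on $Y$, all but finitely many equal to $1$. Suppose that $\E(1-\phi_s)\ll\eta$, and that the derivatives of $\phi_s$ along $X_s,U_s$ are $\ll1-\phi_s$. Put $\phi_I=\prod_{s\in I}\phi_s$ and $\kappa_s=\E\phi_{(-\infty,s]}/\E\phi_{(-\infty,s)}$. Then $\kappa_s=1-O(\sqrt\eta)$, and
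$$\|\phi_{[s-k,s)}(\phi_s-\kappa_s)\|_{(s-k)}\ll e^{-ck},\qquad \E\phi_I\asymp\prod_{s\in I}\kappa_s$$
for all $k\ge0$ and all intervals $I$.
\end{Le}
\begin{proof}
Multiplication by $\phi_s$ is bounded for $\|\cdot\|_{(s)}$, as one sees by expanding $X_s(\delta)U_s(\tau)\phi_s$ in a Fourier series in $\delta$. Also $\|1-\phi_s\|_{(s)}\ll\sqrt\eta$. Writing $1-\phi_s$ as a sum of $X_s$-convolutions of itself and of its fourth derivative gives $|\E(1-\phi_s)f|\ll\sqrt\eta\,|f|_s$.

Let $f^0=f-\E f$. By Lemma \ref{contract},
\begin{align*}
\E\phi_sf&=\E f+O(\sqrt\eta\,\|f\|_{(s+\ell)}),\\
\|(\phi_sf)^0\|_{(s)}&\ll\sqrt\eta\,|\E f|+e^{-c\ell}\|f^0\|_{(s+\ell)},
\end{align*}
with constants independent of $\ell$. So multiplying by the $\phi_s$ in decreasing order preserves the inequality $\|f^0\|\le\E f$, and each step changes the mean by a factor $1-O(\sqrt\eta)$.

Apply this to $f=\phi_{[s',s)}$ and $f'=\phi_{[s',s]}$ as $s'$ decreases, and put $\kappa=\E f'/\E f$. Each step at least halves $\|f'-\kappa f\|/\E f$ and changes $\kappa$ by at most a constant times this quantity. Hence $\kappa=\kappa_s+O(e^{-c(s-s')})$, and both claims follow.
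\end{proof}

\begin{Le}\label{mix}
Let $j\in J$, $l\ne j$ and $k\le cr$, and let $X_s,U_s$ act on the rows $j,l$. Let $|\psi|\le1$ be $B$-Lipschitz along $X_s$, and $e^{cr}$-Lipschitz in $u_j,u_l$ at a base $b$ with $|b_j-b_l-s|\le cr$. Let $P$ be a smooth average of $U_{s+k}(\tau)$ over $|\tau|\le1$. On the set where the rows outside $J\cup\{l\}$ are primitive, $P\psi$ is within $O(Be^{-ck})$ of a constant in $L^1(m_J)$.
\end{Le}
\begin{proof}
Since $P\psi$ is Lipschitz in $u_l$, we may make the row $l$ real and work on $Y_{J\cup\{l\}}$. If $\sigma$ is bounded and has mean zero, then $\|P^*\sigma\|_{(s+k)}\ll1$, so $|P^*\sigma|_s\ll e^{-ck}$. Mollifying $\psi$ along $X_s$ at scale $\delta$ gives $|\langle P\psi,\sigma\rangle|\ll B\delta+\delta^{-2}e^{-ck}$.
\end{proof}

For the rest of this section and in \S\ref{cut}, $Y=Y_{\{j,y\}}$ and $Z(R)=\E_Y\Phi_R$. Let $L^{-d}\le\eta\le c$. We say that $R\subset\cN\cap\cK_j(b)$ is \emph{$\eta$-dilute} if its diameter is at most $\eta^{-1/4}r$ and each hyperplane $t_i-t_l=\mathrm{const}$ contains at most $\eta M$ of its points. By (b), Lemma \ref{ratio} applies to the slices $t_j-t_y=s$ of such a set. In particular
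\begin{equation}\label{lower}
Z(R)\ge\exp(-C\eta^{1/4}r).
\end{equation}

\begin{Le}\label{dominate}
There is $c_0\in(0,1/4)$ such that, for $\eta$-dilute $R$, $l\ne j$ and $k\ge\ell$,
$$Z(R\cap\{k_l\ge k\})\le e^{2\gamma k}Z(R),\qquad\gamma=\eta^{c_0}.$$
\end{Le}
\begin{proof}
For $s\in\ell\Z_{\ge0}$ let $\Phi^s$ be the weight of $R\cap\{k_l\ge s\}$ and $Z_s$ its mean. Let $s$ maximize $Z_se^{-\gamma s}$. By \eqref{lower}, $s\le cr$. It suffices to show that $s=0$.

Suppose $s>0$, and define $\psi_0$ by $\Phi^{s-\ell}=\Phi^s(1-\psi_0)$. Then $\E\psi_0\ll\eta$. Let $n_p=C_1^p\,\ell\lceil\log(1/\eta)\rceil$, with $C_1$ a large integer. Let $P_p$ average the moves $v_j\mapsto v_j+\tau v_l$ of size at most $e^{s+n_p/2}$ at $b$, and put $\psi_{p+1}=|P_p\psi_p-\E\psi_p|$.

Along $\SL_2(\R)$, with moves measured at the points with $k_l=s$, the function $\psi_0$ is $O(1)$-Lipschitz by (b), and $\psi_{p+1}$ is $e^{Cn_p}$-Lipschitz. So Lemma \ref{mix} gives $\E\psi_{p+1}\ll e^{-cn_p}$ as long as $n_p\le cr$. By (b), the moves in $P_p$ change $\Phi^{s+n_p}$ in $L^1$ by
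$$\ll e^{-n_p/2}\sum_{n\in\ell\Z_{\ge0}}e^{-n}Z_{s+n_p+n+\ell}\ll e^{-n_p/4}Z_s .$$
Therefore
$$\E\Phi^{s+n_p}\psi_p\le Z_s\bigl(e^{\gamma n_p}\E\psi_p+Ce^{-n_p/4}\bigr)+\E\Phi^{s+n_{p+1}}\psi_{p+1}.$$
Iterate until $n_p\asymp r$. The last term is then $O(e^{-cr})$, which is harmless by \eqref{lower}. We get $\E\Phi^s\psi_0\ll\eta^cZ_s$, with $c$ independent of $c_0$. For small $c_0$ this gives $Z_{s-\ell}>e^{-\gamma\ell}Z_s$, a contradiction.
\end{proof}

\section{Estimates of cut norms}\label{cut}
Let $v$ be a bounded random vector with $\mathbb P(|\zeta\cdot v|\le\delta|\zeta|)\ll\delta$ for all $\zeta\ne0$ and $\delta\ge B^{-1/2}$. Let $P_v$ average translations by $\tau v$, $|\tau|\le1$. If $\hat a$ vanishes on $|\zeta|\le B$, Plancherel's theorem gives
\begin{equation}\label{radon}
\E_v\|P_va\|_2^2\ll B^{-1/2}\|a\|_2^2 .
\end{equation}

\begin{Le}\label{directions}
Let $V=(v_l)_{l\in S}$, $S\ne\emptyset$, be independent vectors of this kind, with $B=\delta_0^{-C}$. Let $|f(x,V)|\le1$ for $x\in\R^d$, and let $|f(x+\tau v_l,V)-f(x,V)|\le\delta_0^C|\tau|$. Suppose that $f$ has correlation at least $\delta_0$ with a cut function of $(x,V)$, where $x$ ranges over the unit ball. Then, for a fixed smooth cutoff $\chi$,
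\begin{equation}\label{lowfreq}
\E_V\sup_{|\zeta|\le\delta_0^{-C}}\Bigl|\int\chi(x)e(\zeta\cdot x)f(x,V)\,dx\Bigr|\ge\delta_0^C .
\end{equation}
\end{Le}
\begin{proof}
Choose $l\in S$ and apply Cauchy--Schwarz in the other variables of $V$. Let $F$ be the resulting product of $2^{|S|-1}$ copies of $f$. For many values of the doubled variables, $F$ correlates with a product $a(x)a'(v_l)$. Since $F$ is nearly invariant along $v_l$, we may replace $a$ by $P_{v_l}a$. By \eqref{radon} only low frequencies of $a$ contribute. So \eqref{lowfreq} holds for $F$.

If $S=\{l\}$ we are done. Otherwise fix $v_l$, a frequency $\zeta$ from a fine grid, and the second copy of each doubled variable. For a proportion $\delta_0^C$ of the $v_l$, the function $f$ then correlates with a cut function of $x$ and $(v_{l'})_{l'\ne l}$. Use induction.
\end{proof}

Let $S$ be the complement of $\{j,y\}$. Functions on $Y$ are extended by zero.

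\begin{Le}\label{inverse}
Let $J=\{j,y\}$, $L^C\le B\le e^{cr}$ and $H=B^{C_1}$, with $C_1$ large. Let $|f|\le1$ on $Y$ be $B$-Lipschitz in $u_j$ and $e^{CL}$-Lipschitz in $u_y$. Suppose that $f$ changes by at most $1/H$ under the moves $v_j\mapsto v_j+\tau v_l$, $l\in S$, of size at most $H$ at $b$. Suppose also that
$$\Bigl|\E f\,a_y\prod_{l\in S}a_l\Bigr|\ge1/B,$$
where the $a$'s are bounded by $1$, $a_l$ does not depend on $v_l$, and $a_y$ is invariant under $v_y\mapsto v_y+\delta v_j$. Then $|f|_{b_j-b_y}\ge B^{-C}$.
\end{Le}
\begin{proof}
Remove the $a_l$ by Cauchy--Schwarz in all $v_l$, $l\in S$. Restrict $u_j$ to a ball of radius $B^{-C}$ and freeze it in $f$. The product of the copies of $a_y$ is invariant along $v_j$, and $v_j$ is still random. By \eqref{radon}, with a loss $B^C$, the product of the copies of $f$ satisfies \eqref{lowfreq} in the variable $u_y$. Fixing the second copies gives $\|f\|_{b,j}\ge B^{-C}$.

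Consider the spectral measure of $f$ for the abelian group $v_y\mapsto v_y+\delta v_j+\sum\tau_lv_l$, with moves measured at $b$. Let $(\xi,\xi')$ be dual to $(\delta,\tau)$. The move $v_j\mapsto v_j+\sum\sigma_lv_l$ acts by $\xi\mapsto\xi\pm\sigma\cdot\xi'$. Averaging over $|\sigma|\le H$ shows that the set $|\xi|<H^{1/2}|\xi'|$ has spectral mass $\ll H^{-1/2}$.

Hence, up to $O(H^{-1/4})$ in $L^2$, the function $f$ is the sum of its part $f_0$ with $|\xi|\ll H^{1/2}$ and of $O(L)$ pieces $f_\Xi$ with
$$|\xi|\asymp\Xi\ge H^{1/2},\qquad|\xi'|\ll\Xi H^{-1/2}.$$
We use smooth multipliers, so these pieces are bounded.

Restrict $u_y$ to a ball of radius $\rho=B^{-C}H^{1/2}/\Xi$ and rescale. Then $f_\Xi$ is nearly invariant along each $v_l$. On the other hand, integration by parts along $v_j$ bounds the left side of \eqref{lowfreq} by $B^C/(\rho\Xi)\le B^CH^{-1/2}$. By Lemma \ref{directions}, for large $C_1$ the pieces $f_\Xi$ do not account for $\|f\|_{b,j}$. Thus $\|f_0\|_2\ge B^{-C}$, while $\|f_0\|_2\ll H^C|f|_{b_j-b_y}$.
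\end{proof}

Let $F(R)$ be equal to $\Phi_R/Z(R)$ on $Y$ and to $1$ off $Y$.

\begin{Le}\label{cone}
Let $J=\{j,y\}$, with normalization in the row $y$. If $R$ is $\eta$-dilute, then $F(R)$ is $C\eta^{c_0}$-tame at $(b,j)$.
\end{Le}
\begin{proof}
Let $\gamma=\eta^{c_0}$. Let $F_k=F(R\cap\{k_l\ge k\ \text{for all }l\ne j\})$ for $k\le cr$, and $F_k=1$ for larger $k$. By Lemma \ref{dominate} and \eqref{lower}, $F_k\le e^{C\gamma k'}F_{k'}$ for $k'\ge k$. It suffices to prove
\begin{equation}\label{conedecay}
\|F_k-1\|_{b,j}\le e^{-ck}\qquad(k\ge C\log L).
\end{equation}
We use downward induction on $k$.

By (a) and Fej\'er approximation it is enough to consider tests $e(n\cdot u_j)\prod a_i$, where the $a_i$ do not depend on $v_j$ and $|n|\le e^{\delta k}$. This costs a factor $e^{C\delta k}$ and an error $L^Ce^{-\delta k/2}$; here $\delta$ is a small constant. We may also take the $a_i$ constant in $u_y$ on cells of side $e^{-CL}$. Let $\psi$ be the conditional expectation of such a test. Let $P$ be a smooth even average of the moves $v_j\mapsto v_j+\sum_{l\ne j}\tau_lv_l$ of size at most $e^{k/2}$ at $b$. Put $\Theta=\1_Y(P\psi-\E_Y\psi)$.

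We claim that $\|\Theta\|_1\le e^{-c_1k}$, with $c_1$ independent of small $\delta$. Pair $\Theta$ with a bounded $\sigma$ of mean zero. By the regularity of $\psi$ we may first smooth $\sigma$ along all moves of the real rows at scale $e^{-C'L}$, and along the diagonal of $\SL_2(\R)$ at scale $1/B$. Here $B=e^{c_2k}$ and $c_2$ is small. Then $f=P\sigma$ satisfies the regularity hypotheses of Lemma \ref{inverse}. By Lemma \ref{contract}, $|f|_{b_j-b_y}\ll e^{-ck}$. So $\E f\psi\ll1/B$, and the claim follows.

The moves in $P$ change $F_k$ by a factor $1+O(L^Ce^{-k/2})$. Thus $\E(F_k-1)\psi=\E F_k\Theta+O(L^Ce^{-k/2})$. By \eqref{unfold}, $\Theta$ is $e^{Ck}$ times an average of tests at $(b,j)$: after a move the smooth factors have derivatives $e^{O(k)}$, and the contributing $g$ have measure $e^{O(k)}$. Hence
$$|\E F_k\Theta|^2\ll e^{C\gamma C_2k}\,\E F_{C_2k}|\Theta|^2\ll e^{C\gamma C_2k}\bigl(e^{-c_1k}+e^{Ck}\|F_{C_2k}-1\|_{b,j}\bigr).$$
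Choose $\delta$, then $c$ in \eqref{conedecay}, then $C_2$ large. For small $\eta$ the induction closes.
\end{proof}

\begin{Le}\label{local}
Let $J=\{j\}$, let $b'$ be as in Lemma \ref{change}, and let $C\log L\le w\le cr(b')$. Let $f=\1_Y(\Phi_{R'}-\kappa\Phi_R)$, where $R\subset R'$ and $0\le\kappa\le1$. Suppose that, relative to $b'$, the points of $R'$ satisfy
$$0\le k_y\ll w,\qquad k_l\ge w\quad(l\in S),$$
and that $|f|_{b'_j-b'_y}\le e^{-cw}$. If $R''$ does not meet the interior of $\cK_j(b')$, then $\|f\Phi_{R''}\|_{b,j}\le e^{-c'w}$.
\end{Le}
\begin{proof}
Transfer the test to $b'$ by Lemma \ref{change}. Each point of $R''$ lies in some $\cK_i(b')$ with $i\ne j$. By (a), partitioning the ranges of the $u_i$ writes $\Phi_{R''}$, up to $O(\delta L^C)$, as a sum of $\delta^{-C}$ tests. Since $f$ is $e^{Cw}$-Lipschitz in $u_y$, we may make the row $y$ real, keeping its rounded value in the factors $a_l$, $l\in S$. Now apply Lemma \ref{inverse}, with $B$ a small power of $e^w$ and $1/\delta$ a small power of $B$.
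\end{proof}

\section{The weight attached to one vertex}\label{vertex}
Fix $j$ and let $J=\{j\}$. Let $\cN_j$ consist of the $t\in\cN$ whose largest coordinate is $t_j$; ties are always broken by index. If $t_i$ is the second largest coordinate, we say that $t$ lies in \emph{part $i$} and has \emph{level} $s(t)=t_j-t_i$. Let $z(t)$ be the difference between the second and third largest coordinates.

Write $Y_i=Y_{\{j,i\}}$ and $\cY=\bigcap_iY_i$. The function $\1_{\cY}$ is a test at every base. For $R\subset\cN_j$ let $F(R)$ be the product over $i$ of the functions $F(R\cap\text{part }i)$, the $i$-th being defined on $Y_i$.

Let $b(s)$ be obtained from $o$ by advancing all faces of $\cK_j(o)$ by $s$. Then $r(b(s))=(L-s)/d$. The points of level $\ge s$ lie in $\cK_j(b(s))$, and those of part $i$ and level $<s$ lie in $\cK_i(b(s))$.

Put $s_m=(1-\theta^m)L$ and $r_m=r(b(s_m))$. Let $m_*$ be the first $m$ with $r_m\le L^{1/4}$. The levels in $[s_m,s_{m+1})$ form \emph{block $m$}. For $m<m_*$ its parts are $\eta_m$-dilute, with $\eta_m=C\varepsilon\theta^m$, in the cones just named. Put $\gamma_m=C\eta_m^{c_0}$.

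\begin{Le}\label{transmit}
Let $s_m\le s\le s_{m+1}$, let the points of $R,R'$ have levels in $[s_m,s)$, and let $f$ be tame at $(b(s),j)$. Up to negligible errors,
$$\|fF(R)\Phi_{R'}\|_{b(s_m),j}\ll L^C\|f\|_{b(s),j}^c,\qquad
\E|f|F(R)\ll L^{C\gamma_m}\E|f|+L^{-10}.$$
\end{Le}
\begin{proof}
Apply Lemma \ref{cone} with $(i,j)$ in place of $(j,y)$, and then round the row $i$. It shows that the $i$-th factor of $F(R)\Phi_{R'}$ is $\gamma_m$-tame at $(b(s),i)$. Transfer the test to $b(s)$ by Lemma \ref{change}(i), and absorb its factor $a_i$ into this $i$-th factor. Now use Lemma \ref{tame}.
\end{proof}

Fix $s\le s_{m_*}$. For $k\le cr_{m+1}$ put
$$S_{m,k}=F\bigl(\{t:\ s_m+k\le s(t)<\min(s,s_{m+1}),\ z(t)\ge100k\}\bigr),$$
and put $S_{m,k}=1$ for larger $k$. Define $F_{m,k}=S_{m,k}F_{m+1,Kk}$ and $F_{m_*,k}=1$.

\begin{Le}\label{majorant}
If $K$ is large, then $\|F_{m,k}-1\|_{b(s_m),j}\le e^{-ck}$ for $k\ge C\log L$. These functions form a tower whose exponent tends to $0$ with $\varepsilon$.
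\end{Le}
\begin{proof}
Build up $S_{m,k}$ by adding the slices of its parts in increasing order of level. Consider the increment due to the slice $\phi_\sigma$ of part $i$ and level $\sigma$. On each atom of the partition generated by the sets $Y_l$, it is a constant $\ll e^{\gamma_mk}$ times
$$\1_{Y_i}\,\phi_{[\sigma-k,\sigma)}(\phi_\sigma-\kappa_\sigma)\cdot\Phi_{R''}\cdot F(R).$$
Here $R$ consists of the points of level $<\sigma-k$, and $R''$ of the remaining points of the other parts that are already present.

Apply Lemma \ref{local} with $b=b(\sigma-k)$, $y=i$ and $w=k$, advancing the faces other than $i$ by $50k$. Its hypothesis on $|f|$ holds by Lemma \ref{ratio}. Then apply Lemma \ref{transmit} and sum over the $O(L)$ slices. This gives $\|S_{m,k}-1\|_{b(s_m),j}\le e^{-2ck}$.

By downward induction on $m$ and Lemma \ref{transmit}, the norm of $(F_{m+1,Kk}-1)S_{m,k}$ is $\ll L^Ce^{-c'cKk}$, up to a negligible error. This proves the bound for a constant $K$ independent of $\theta$.

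Apply Lemma \ref{dominate} at $b(s_m)$ to the condition on $s(t)$, and at $b(s_{m+1})$ to the condition on $z(t)$. With \eqref{lower} it gives $S_{m,k}\le e^{C\gamma_mk'}S_{m,k'}$ for $k'\ge k$. Finally $\sum_mK^m\gamma_m\to0$ with $\varepsilon$ once $K\theta^{c_0}\le1/2$.
\end{proof}

We also require $K\ge1/c$, with $c$ from Lemma \ref{transmit}. Put
$$w(s)=A\log L\cdot\Bigl(\frac{L}{L-s}\Bigr)^{\log K/\log(1/\theta)}.$$
Thus $w(s_m)=K^mA\log L$, and $w\le L^{1/100}$ on $[0,s_{m_*}]$. On an interval of length $O(w)$ the function $w$ varies by a factor $1+o(1)$, and we treat it as constant there. Call $t$ \emph{regular} if $z(t)\ge100w(s(t))$, and \emph{singular} otherwise. Let $R_j^0$ be the set of regular points of level at most $10w(0)$.

\begin{Th}\label{decomp}
Let $\gamma>0$, and let $\theta$ and then $\varepsilon$ be small enough. There is a number $Z_j\ge e^{-C\sqrt\varepsilon L}$ such that
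$$\1_{\cY}\,\Phi_{\cN_j}/Z_j=\1_{\cY}F(R_j^0)+E_j+E_j' .$$
The left side and the first term on the right are $\gamma$-tame at $(o,j)$. The functions $E_j,E_j'$ are tame, and
$$\|E_j\|_{o,j}\ll L^{C-cA},\qquad \E|E_j'|\ll L^{-2/5}.$$
\end{Th}
\begin{proof}
All functions below carry the factor $\1_{\cY}$. We add the points of level $<s_{m_*}$ in groups, dividing the weight of each group by a constant $\kappa$.
\begin{itemize}
\item The regular points of part $i$ and level $s$ are added at time $s$. Their constant is given by Lemma \ref{ratio}, applied to all regular points of part $i$.
\item The singular points of part $i$ and level $s$ whose third largest coordinate is $t_l$ are added at time $s+3w$. Their constant is defined in step 2 below.
\end{itemize}
The points of level $\ge s_{m_*}$ are added last, with $\kappa=1$. Let $Z_j$ be the product of all the constants.

A singular group $\mathcal A$ will have $1-\kappa\ll|\mathcal A|/M$. Block $m$ contains $\ll w(s_{m+1})r_m^{d-2}$ singular points. So, by Lemma \ref{ratio}, the normalized weight of any range of levels in block $m$ equals
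\begin{equation}\label{block}
O(L^{\gamma_m})\cdot F(\text{regular points})\,\Phi_{\text{singular points}},
\end{equation}
where the first factor is a constant. This also gives the lower bound for $Z_j$.

Consider the normalized weight of the levels in $[s_m,s)$. By Lemma \ref{dominate} it is at most $F_{m,w(s_{m+1})}$ times
$$C^{m_*}\exp\Bigl(CA\log L\sum_{m'}K^{m'}\gamma_{m'}\Bigr)\le L^\gamma .$$
Hence it is $\gamma$-tame at $(b(s_m),j)$, by Lemma \ref{majorant}.

Take a group of level $s$. Its increment is the normalized weight of the levels $<s-4w$, times a constant $\le L^{1/100}$, times a bounded \emph{local factor} involving only points of $\cK_j(b(s-4w))$. We will write each local factor as $f+f'$, where $f,f'$ are tame and
\begin{equation}\label{split}
\|f\|_{b(s-4w),j}\le e^{-cw},\qquad\E|f'|\ll w^3/L^2 .
\end{equation}
Granting this, multiply by the blocks \eqref{block} one at a time, from the inside out, and use Lemma \ref{transmit}. All the intermediate products are tame, by the previous paragraph. Since $w\ge K^mA\log L$ in block $m$, the term $f$ contributes $\ll L^{C-cA}$ to $\|E_j\|_{o,j}$. The $L^1$ norm of $f'$ grows by a factor at most $L^{1/10}$. There are $O(L)$ groups. It remains to prove \eqref{split} and to treat the two ends of the process.

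\begin{enumerate}
\item \emph{Regular groups.} No singular point of level $\ge s-w$ is present. So Lemmas \ref{ratio} and \ref{local} apply as in the proof of Lemma \ref{majorant}, and we take $f'=0$.

\item \emph{Singular groups.} Write $k_p=t_j-t_p$. On the group $\mathcal A$ we have $k_i=s$, $k_l<s+100w$, and $k_p\ge s$ for all $p\ne j$. Divide the points already present whose level is $\ge s-4w$ into three sets:
\begin{align*}
\mathcal C&=\{s(t)\ge s-w,\ \ k_i,k_l\le s+110w\},\\
\mathcal D&=\{z(t)<200w\}\setminus\mathcal C,\qquad
\mathcal B=\{z(t)\ge200w\}.
\end{align*}
We have $|\mathcal A|/M\ll w/L$ and $|\mathcal C\cup\mathcal D|/M\ll w^2/L$. Define $\kappa=\E_{Y_i}\Phi_{\mathcal C\cup\mathcal A}/\E_{Y_i}\Phi_{\mathcal C}$. Then $1-\kappa\ll|\mathcal A|/M$. Put
$$f=\Phi_{\mathcal B}\Phi_{\mathcal C}(\Phi_{\mathcal A}-\kappa),\qquad f'=(\Phi_{\mathcal D}-1)f .$$

Let $t\in\mathcal A$ and $t'\in\mathcal D$. For some $p$ the values $k_p(t)$ and $k_p(t')$ differ by at least $w$, and the smaller is at most $s+100w$. Average over the moves $v_j\mapsto v_j+\tau v_p$ at the scale midway between them. This hardly changes one of $\beta_t,\beta_{t'}$, and Lemma \ref{mix} applies to the other. So $\E\1_{\cY}\beta_t\beta_{t'}\ll M^{-2}+e^{-cw}\ll M^{-2}$. (If the difference exceeds $w$, use the scale $w/2$ above the smaller value.) Summing over $t,t'$ gives the bound for $f'$.

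In $f$, replace the slices of $\mathcal B$ of level $\ge s-2w$ by their constants from Lemma \ref{ratio}, starting with the highest level. For a slice of part $p$ and level $\sigma$ the error is covered by Lemma \ref{local}. We place the face $p$ at $k_p=\sigma-w$ and the other faces at $k_{p'}=s+150w$. The points of $\mathcal A\cup\mathcal C$ lie outside this cone, because one of $i,l$ differs from $p$. So do the other parts of $\mathcal B$.

There remains a constant times $\Phi_{\mathcal C}(\Phi_{\mathcal A}-\kappa)\Phi_{R''}$, where $R''$ has levels $<s-2w$. The function $\Phi_{\mathcal C}(\Phi_{\mathcal A}-\kappa)$ has mean zero on $Y_i$, and its norm $\|\cdot\|_{(s-w)}$ is at most $L^C$. Lemmas \ref{contract} and \ref{local}, with $b'=b(s-2w)$, complete the proof of \eqref{split}.

\item \emph{The ends.} The last group has $\ll L^{(d-1)/4}\ll ML^{-1/2}$ points. So its local factor at $b(s_{m_*})$ has $L^1$ norm $\ll L^{-1/2}$, and we put its increment into $E_j'$. We start the process at time $10w(0)$. The normalized weight at that time differs from $F(R^0_j)$ only through $\ll Mw^2/L$ singular points. This difference also goes into $E_j'$. \qedhere
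\end{enumerate}
\end{proof}

\section{The distribution of the determinant}\label{determinant}
Now $J=\emptyset$. Let $\cP$ be the event that every $d-1$ rows of $h$ are primitive. It says that each $\mathbf e_i$ generates $\Z^d/\Lambda$. Equivalently, $\Lambda=\Lambda(a,N)$ with all $a_i$ prime to $N=\det h$. Let $|G|\le1$ be supported in $[Q/2,2Q]$, and put $\Psi=G(\det h)\1_{\cP}$.

Let $G_T$ be obtained from $G$ by the Fourier multiplier
$$\sum_{q\le T}\ \sum_{(n,q)=1}\chi\bigl(Q(\xi-n/q)/T\bigr),$$
where $\chi$ is a smooth cutoff equal to $1$ near $0$. We use the Ionescu--Wainger theorem in the form \cite[Theorem 3.3]{KMPWW}: for even $p$, $\delta>0$ and $T\le Q^{c(p)}$, this multiplier has norm $O_{p,\delta}(T^\delta)$ on $\ell^p(\Z)$.

Let $n_j$ be the greatest common divisor of the cofactors of the row $j$. Put
$$\Psi_T=G_T(\det h)\prod_j\sum_{q\mid n_j,\ q\le T}\mu(q).$$
At any base, $\Psi_T$ is $T^C$ times an average of products of bounded functions of single rows. The Hermite normal form gives $\mathbb P(n_j=n)\ll n^{-3/2}$ and $\mathbb P(\det h=N)\ll L/Q$. So $\|\Psi_T\|_p\ll LT^\delta$.

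Let $[\Theta]_b$ be the box norm at $b$. Its $2^d$-th power is the mean of the product of $\Theta$ over the $2^d$ matrices formed from two independent copies of each row.

\begin{Le}\label{box}
Let $o'$ be the base with $o'_1-o'_l=L/2$ for all $l>1$. For $L^C\le T\le Q^c$,
$$[\Psi-\Psi_T]_{o'}\ll T^{-c},\qquad[\Psi_{T^2}-\Psi_T]_o\ll T^{-c}.$$
\end{Le}
\begin{proof}
We first show that if $|G'|\le1$ and $[G'(\det h)]_{o'}\ge\delta\ge Q^{-c}$, then for some $q\le\delta^{-C}$
\begin{equation}\label{progression}
\sum_{N\ll Q}\bigl|\E_{n\le\delta^CQ}\,G'(N+qn)\bigr|\ge\delta^CQ .
\end{equation}
We may restrict to $\|g\|\le\delta^{-C}$. The function $G'(\det h)$ correlates with a cut function. It is exactly invariant under $v_1\mapsto v_1+\tau v_l$ for integers $|\tau|\le Q^{1/2}$.

Repeat the proof of Lemma \ref{directions} with $x=v_1\in\Z^d$. In place of \eqref{radon}, use Vinogradov's lemma on bilinear sums: if $\E_{v_l}|\E_\tau e(\tau\zeta\cdot v_l)|^2\ge\delta^C$, then $\zeta$ is within $\delta^{-C}e^{-o'_1}$ of a rational point with denominator at most $\delta^{-C}$. We find that, for a proportion $\delta^C$ of the other rows, $G'(\det h)$ correlates with $e(\zeta\cdot v_1)$ for such a $\zeta$. Let $q'$ be the denominator. We may assume that $q'$ and $n_1\le\delta^{-C}$ are fixed.

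For each $n$ there is an integer translation of $v_1$ that changes the determinant by $nn_1$. Reduced modulo the other rows, it has size $\ll nn_1/Q+Q^{-1/2}$ at $o'$. For $n\le\delta^CQ$, its multiple by $q'$ hardly changes $e(\zeta\cdot v_1)$ or the cutoff. The same translations show that, given the other rows, each value of the determinant has probability $\ll n_1/Q$. This gives \eqref{progression} with $q=q'n_1$.

For $G-G_T$, the left side of \eqref{progression} is $\ll\delta^{-C}Q/T$ by Plancherel's theorem. Truncate $G-G_T$ at height $B$, a small power of $T$. By the multiplier theorem with $p$ large, the discarded part has norm $\le B^{-C}$ in $L^{2^d}$, with $C$ as large as we need. Applying \eqref{progression} to the rest gives $[(G-G_T)(\det h)]_{o'}\ll T^{-c}$. Multiplication by the cut function $\1_{\cP}$ does not increase the box norm. Replacing $\1_{\cP}$ by the truncated M\"obius sums costs $O(T^{-c})$ by H\"older's inequality. This proves the first bound.

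For the second, expand the box norm of $\Psi_{T^2}-\Psi_T$. Each term is a periodic function of the entries, with period at most $T^C$, times a $T^C$-Lipschitz function of the $u_i$. Up to $O(T^CQ^{-c})$ its mean is the product of the two means, and this does not depend on the base. So the second bound follows from the first.
\end{proof}

\begin{Le}\label{replace}
Let $F=\prod_jf_j$, where $f_j$ is tame at $(o,j)$. Suppose that $F$ is a linear combination, with coefficients of total size at most $Q^{c}$, of products of indicators $\1_{Y_{\{i,j\}}}$ and weights $\Phi_R$, each normalized in some row. Then
$$\E(\Psi-\Psi_T)F\ll L^CT^{-c}\qquad(L^C\le T\le Q^c).$$
\end{Le}
\begin{proof}
Square $T$ repeatedly until it reaches a value $T_*$ between two small fixed powers of $Q$. By (a), at the base $o'$ each product of weights is within $O(\delta L^C)$ of a mixture of weight $\delta^{-C}$. So Lemma \ref{box} gives $\E(\Psi-\Psi_{T_*})F\ll Q^{-c}$.

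It remains to treat $\Theta=\Psi_{T^2}-\Psi_T$ at the base $o$. Let $\nu_j$ be the term $\bar F_{T'}$ of the $j$-th averaged tower, where $T'=T^{C_1}$. If $C_1$ is large, Lemma \ref{counting} allows us to replace every copy of $\nu_j$ by $1$, with error $O(1/T)$, in any average involving two copies of each row and at most $2^d$ copies of $\Theta$.

Freeze $u_j$ in $f_j$ on cells of diameter $\delta$, as in Lemma \ref{tame}. The error is $\ll\delta L^CT^{C\gamma_0}\|\Theta\|_2$, by Cauchy--Schwarz with the weight $\prod\nu_j$. To each of the $\delta^{-C}$ main terms apply Cauchy--Schwarz in $v_1,\dots,v_d$ with the weights $\nu_j$. After the weights are removed, the bound is $L^CT^{C\gamma_0}([\Theta]_o+T^{-c})$. Take $\delta$ to be a small negative power of $T$, use Lemma \ref{box}, and sum.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
Put $\Phi=\prod_j\Phi_{\cN_j}$, where the $j$-th factor is normalized in the row $j$.

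\begin{Le}\label{good}
Let $N\in[Q,2Q]$. If $\Phi\ge e^{-L}$ at $\Lambda(a,N)$, then \eqref{goal} holds.
\end{Le}
\begin{proof}
The hypothesis gives $\beta_t<1$ for all $t\in\cN$, and $\sum\beta_t\ll L$. So $H_t\ll M$ and $\sum_tH_t^\alpha\ll LM^\alpha$. A lattice vector with $\overline x=Q/H$, $H\ge1$, forces $H_t\gg H$ at a net point near $t_i=\log\max(1,|x_i|)+d^{-1}\log H$. Hence $\rho\gg Q/M$.

For $P_\alpha$ we use a dyadic form of Bykovskii's reduction to relative minima \cite{Byk}. For $\mu\in\Z^d_{\ge0}$ let $B_\mu=\{|x_i|<2^{\mu_i}\}$ and $|\mu|=\sum\mu_i$. Call $\mu$ critical if $B_\mu$ contains no nonzero lattice vector but some $B_{\mu+\mathbf e_i}$ does. A box $B_\nu$ with a nonzero lattice vector contains a critical $B_\mu$, and so contains $\ll2^{|\nu|-|\mu|}$ lattice vectors. Summing over $\nu$ gives
$$P_\alpha\ll\sum_{\mu\ \mathrm{critical}}2^{-\alpha|\mu|}.$$
For critical $\mu$, Minkowski's theorem gives $H=Q2^{-|\mu|}\gg1$, and $H_t\gg H$ at the corresponding net point. Each pair $(t,H)$ arises $O(1)$ times. Hence $P_\alpha\ll Q^{-\alpha}\sum_tH_t^\alpha\ll Q^{-\alpha}LM^\alpha$.
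\end{proof}

Let $\mathcal X$ be the set of $N\in[Q,(1+c)Q]$ for which no lattice in $\cP$ of determinant $N$ has $\Phi\ge e^{-L}$. Take $G=\1_{\mathcal X}$. There are $\varphi(N)^{d-1}$ lattices of determinant $N$ in $\cP$, where $\varphi$ is Euler's function. Therefore
\begin{equation}\label{sizes}
\E\Psi\gg\frac{|\mathcal X|}{Q(\log L)^{d}},\qquad
\E\,\Psi\,\Phi\Big/\prod_jZ_j\le e^{-L/2}.
\end{equation}
On $\cP$ all the indicators $\1_{Y_{\{i,j\}}}$ equal $1$. We keep them as factors without further mention.

Apply Theorem \ref{decomp} to one $j$ at a time, rounding the row $j$. By Lemma \ref{tame}, the terms with $E_j'$ contribute $O(L^{-3/8})$ if $\gamma$ is small. In the terms with $E_j$, replace $\Psi$ by $\Psi_T$ with $T=L^{C}$ by Lemma \ref{replace}, and then apply Lemma \ref{tame}. (A function of one row is absorbed into a factor $f_i$ belonging to another row.) For large $A$ we obtain
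\begin{equation}\label{reduce}
\E\,\Psi\,\Phi\Big/\prod_jZ_j=\E\,\Psi\prod_jF(R_j^0)+O(L^{-3/8}).
\end{equation}

Let $w=w(0)$. Let $W_{ij}$ be the set of points of $R_i^0\cup R_j^0$ whose two largest coordinates are $t_i$ and $t_j$. On $W_{ij}$ we have $|t_j-t_i|\le10w$, and $t_j-t_l\ge100w$ for $l\ne i,j$. A point of any other set $W_{i'j'}$ has $t_j-t_l\le10w$ for some $l\ne i,j$.

The normalizations in the rows $i$ and $j$ differ by a diagonal element of $\SL_2(\R)$ that depends only on $\det h$. Split $G$ into pieces supported on intervals of length $QL^{-C}$, and freeze this element on each piece. By (a), this changes the weights by a factor $1+O(1/L)$. The weight of $W_{ij}$ is now a product of slices on $Y_{\{i,j\}}$ to which Lemma \ref{ratio} applies. A fixed bounded diagonal move affects none of the estimates above.

For each piece replace $\Psi$ by $\Psi_T$, with $T$ a sufficiently large power of $L$. Then replace the slices of $W_{ij}$ by their constants, in decreasing order of $\sigma=t_j-t_i$. To bound the error, use the base whose face $i$ is at $t_j-t_i=\sigma-w$ and whose other faces are at $t_j-t_l=50w$. At this base $\Psi_T$ is $L^C$ times an average of tests. All the other sets $W_{i'j'}$ lie outside its cone $\cK_j$. So Lemma \ref{local} bounds the error by $L^Ce^{-cw}$.

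Do this for every pair $\{i,j\}$. By Lemma \ref{ratio}, the mean of the weight of $W_{ij}$ is comparable to the product of the means of its two halves. Hence the constant that remains is $\asymp1$. Returning from $\Psi_T$ to $\Psi$ and summing over the pieces, we get for large $A$
$$\E\,\Psi\prod_jF(R_j^0)\ge c\,\E\Psi-O(1/L).$$
Together with \eqref{sizes} and \eqref{reduce} this gives $|\mathcal X|\ll QL^{-1/3}$. By Lemma \ref{good}, every other $N\in[Q,(1+c)Q]$ satisfies \eqref{goal}. Summing over a geometric progression of values of $Q$ proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{Bad} D. Badziahin, \emph{On multiplicatively badly approximable numbers}, Mathematika 59 (2013), 31--55.
\bibitem{Bakh} N. S. Bakhvalov, \emph{Approximate computation of multiple integrals}, Vestnik Moskov. Univ. (1959), no. 4, 3--18.
\bibitem{BK} J. Bourgain, A. Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. 180 (2014), 137--196.
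\bibitem{Byk} V. A. Bykovskii, \emph{The discrepancy of the Korobov lattice points}, Izv. Math. 76 (2012), 446--465.
\bibitem{CFZ} D. Conlon, J. Fox, Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015), 733--762.
\bibitem{FrK} R. Fregoli, D. Kleinbock, \emph{On multiplicatively badly approximable vectors}, arXiv:2211.04523.
\bibitem{FK} D. A. Frolenkov, I. D. Kan, \emph{A reinforcement of the Bourgain--Kontorovich's theorem by elementary methods}, arXiv:1207.4546.
\bibitem{GL} S. Gou\"ezel, C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006), 189--217.
\bibitem{GT} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.
\bibitem{Ill} A. A. Illarionov, \emph{Refinement of Bakhvalov's estimate for the error of Korobov's quadrature formulas}, Math. Notes 113 (2023), 864--868.
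\bibitem{Kan} I. D. Kan, \emph{A strengthening of a theorem of Bourgain--Kontorovich V}, arXiv:1604.04884.
\bibitem{Kl} D. Kleinbock, \emph{Badly approximable systems of affine forms}, J. Number Theory 79 (1999), 83--102.
\bibitem{Kor} N. M. Korobov, \emph{Approximate evaluation of repeated integrals}, Dokl. Akad. Nauk SSSR 124 (1959), 1207--1210.
\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.
\bibitem{PP} S. Peluse, S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, arXiv:1903.02592.
\bibitem{PS} Y. Peres, W. Schlag, \emph{Two Erd\H os problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. 42 (2010), 295--300.
\bibitem{Rat} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987), 267--288.
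\bibitem{Shk} I. D. Shkredov, \emph{On some results of Korobov and Larcher and Zaremba's conjecture}, arXiv:2603.14116.
\bibitem[19a]{Z72} S. K. Zaremba, \emph{La m\'ethode des ``bons treillis'' pour le calcul des int\'egrales multiples}, in: Applications of Number Theory to Numerical Analysis, Academic Press, 1972, 39--119.
\bibitem[19b]{Z74} S. K. Zaremba, \emph{Good lattice points modulo composite numbers}, Monatsh. Math. 78 (1974), 446--460.
\bibitem[20]{Zh} X. Zhang, \emph{Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture}, arXiv:2605.02518.
\end{thebibliography}
\end{document}
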